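\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tR}{\widetilde{\mathbb{R}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SW}{\mathit{SW}}

\begin{document}
\title{A sharp slice genus bound from the $\frac{10}{8}$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the slicing obstruction of Donald and Vafaee to knots of every slice genus. If a simply connected spin $4$-manifold $X$ is bounded by $0$-surgery on $K$, then $g_4(K)\ge\frac54|\sigma(X)|-b_2(X)$, and equality occurs in every odd genus. Up to an additive constant, this is twice the bound obtained by capping off $X$ and applying the $\frac{10}{8}+4$ theorem. It follows from a version of that theorem for spin $4$-manifolds bounded by the product of a circle and a surface.
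\end{abstract}
\maketitle

\section{Introduction}

The \emph{slice genus} $g_4(K)$ of a knot $K\subset S^3$ is the least genus of a smooth oriented surface in $D^4$ with boundary $K$. The familiar lower bounds for it, such as the signature, $\tau$ \cite{OS} and $s$ \cite{Ra10}, are computed from the knot itself. Donald and Vafaee \cite{DV} gave a test for $g_4(K)=0$ whose input is an auxiliary $4$-manifold: if $K$ is slice and $X$ is a spin $2$-handlebody with boundary $S^3_0(K)$, then $b_2(X)=1$ or $4b_2(X)\ge5|\sigma(X)|+12$. Truong \cite{Tr} raised $12$ to $20$ for $b_2(X)\neq1,3,23$, by replacing Furuta's $10/8$ theorem \cite{Fu} with the $10/8+4$ theorem of Hopkins, Lin, Shi and Xu \cite{HLSX}. Manolescu, Marengon and Piccirillo \cite{MMP} extended this to null-homologous disks in spin $4$-manifolds. Here we drop the assumption that $K$ bounds a disk, and find the optimal rate at which the inequality weakens as the genus grows.

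Unless we say otherwise, $4$-manifolds and surfaces are smooth, compact, connected and oriented. Put $\fq(1)=3$ and, for $p\ge2$,
\[
\fq(p)=\begin{cases}2p+2&p\equiv1,2,5,6\pmod 8,\\ 2p+3&p\equiv3,4,7\pmod 8,\\ 2p+4&p\equiv0\pmod 8.\end{cases}
\]
For an integer $e$, let $B(e)$ be the least integer $b\ge0$ such that $b+\max(0,4p-e)\ge\fq(p)$ for all $p\ge1$. Then $B(4p)\ge\fq(p)$. Choosing $p$ with $4p-2\le e\le4p+1$ gives
\begin{equation}\label{eq:B}
B(e)\ge\begin{cases}\lfloor e/2\rfloor&\text{for all }e,\\ e/2+1&\text{for }e=4\text{ and }e\ge6,\\ \lfloor3e/4\rfloor&\text{for }e\le13.\end{cases}
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $K\subset S^3$ bound a surface of genus $g$ in $D^4$, and let $X$ be any spin $4$-manifold with $\partial X=S^3_0(K)$. Then $e=\frac14|\sigma(X)|-g$ is an integer and
\[
\min\{b^+(X),b^-(X)\}\ge B(e).
\]
\end{thm}

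\begin{cor}\label{cor:main}
If in addition $b_1(X)=0$, for instance if $X$ is a $2$-handlebody, then
\[
4b_2(X)+4g\ge5|\sigma(X)|.
\]
If $e=4$ or $e\ge6$, the right side can be replaced by $5|\sigma(X)|+12$.
\end{cor}

For $g=0$, Rokhlin's theorem gives $e=4p$, and Theorem~\ref{thm:main} contains the theorems of Donald--Vafaee and Truong. In that case it says only what follows by gluing from the full statement of \cite{HLSX}. The new content is in positive genus. The established way to handle genus is to trade each handle of the surface for an $S^2\times S^2$ summand \cite{Ka,Ya}; see \cite{Ac} and, recently, \cite{Ue} for such uses of the $10/8$ theorem. This gives $4b_2(X)+8g\ge5|\sigma(X)|$ up to an additive constant, and we replace $8g$ by $4g$. Even the $11/8$ conjecture, applied to the resulting closed manifold, would give only $\min b^\pm(X)\ge\frac3{16}|\sigma(X)|-g$ up to a constant. That is asymptotically weaker than Theorem~\ref{thm:main} once $g>|\sigma(X)|/8$.

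The same gain holds for closed surfaces. As we explain in Section~\ref{sec:twist}, this strengthens the blow-up procedure of \cite{DV} as a test for sliceness.

\begin{thm}\label{thm:char}
Let $\Sigma$ be a closed surface of genus $g$ in a closed $4$-manifold $Z$. Suppose that $\Sigma$ is dual to $w_2(Z)$, that $[\Sigma]$ is not torsion, and that $\Sigma\cdot\Sigma\ge0$. Then
\[
b^+(Z)-1\ge B\big(\tfrac14(\Sigma\cdot\Sigma-\sigma(Z))-g\big).
\]
\end{thm}

The key step is a $10/8+4$ theorem for spin manifolds with boundary $S^1\times\Sigma$. Instead of capping off this boundary, we impose a nonlinear boundary condition on the Seiberg--Witten equations. The quadratic form of the Dirac operator on $S^1\times\Sigma$ is governed by a holomorphic function, and the factor of two comes from the fact that a smooth affine variety has the homotopy type of a complex of half its real dimension.

Several ingredients have precedents. The analytic framework is that of Bauer--Furuta \cite{BF}, Manolescu \cite{Ma03} and Khandhawit \cite{Kh}. Relative $10/8$ inequalities for homology spheres are due to Manolescu \cite{Ma14}. Hakamada \cite{Ha} applies \cite{HLSX} to almost-rational plumbed boundaries by mapping their Floer spectra to spheres, and our boundary condition plays the role of such a map. The holomorphic function is the superpotential used by Wang \cite{Wa}. A term $g/2$ also occurs in the Heegaard Floer bounds of Rasmussen \cite{Ra04} and Juh\'asz--Zemke \cite{JZ}, and the semidefinite case of Theorem~\ref{thm:filling} below follows from work of Behrens and Golla \cite{BG}.

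In Section~\ref{sec:examples} we show that the coefficient of $g$ is optimal, and that Theorem~\ref{thm:main} is exactly optimal in every genus when $e\le13$. For larger $e$ our examples have $\min b^\pm=\lfloor3e/4\rfloor$. A matching lower bound would imply the $11/8$ conjecture, and we do not prove it.

\section{The Genus Bound}

Let $G=\operatorname{Pin}(2)=S^1\cup jS^1$. It acts on $\HH$ by left multiplication and on the line $\tR$ through $G/S^1=\{\pm1\}$. We use the following theorem, due to Furuta for $p=1$ and to Hopkins, Lin, Shi and Xu for $p\ge2$. In their language, the map in it represents a Furuta--Mahowald class of level $(p,q)$.

\begin{thm}[{\cite{Fu}, \cite[\S\S1.2--1.3]{HLSX}}]\label{thm:HLSX}
Let $p\ge1$ and $q,u,v\ge0$. Suppose there is a pointed $G$-map
\[
S^{(u+p)\HH\oplus v\tR}\longrightarrow S^{u\HH\oplus(v+q)\tR}
\]
whose restriction to the $S^1$-fixed points is $G$-homotopic to the map induced by a linear injection. Then $q\ge\fq(p)$.
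\end{thm}

From it we will deduce:

\begin{thm}\label{thm:filling}
Let $M$ be a spin $4$-manifold with $\partial M=S^1\times\Sigma$, where $\Sigma$ is a closed surface of genus $g$. Then $8$ divides $\sigma(M)$, and $b^+(M)\ge B(-\frac14\sigma(M)-g)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
After mirroring we may assume $\sigma(X)\le0$. Let $X_K$ be the trace of $0$-surgery on $K$, and let $\Sigma\subset X_K$ be the union of the given surface and the core of the $2$-handle. The complement $X'$ of an open tubular neighbourhood of $\Sigma$ is a spin cobordism between $S^1\times\Sigma$ and $S^3_0(K)$, with zero intersection form.

The class dual to $\Sigma$ in $H^2(X_K)$ vanishes, so some class in $H^1(X';\Z)$ takes the value $1$ on a meridian of $\Sigma$. The cocore of the handle meets $\Sigma$ once, so this class restricts to a generator of $H^1(S^3_0(K);\Z)$. Hence both spin structures on $S^3_0(K)$ extend over $X'$, and $M=X\cup-X'$ is spin. Also $H_1(S^3_0(K);\Q)$ injects into $H_1(X';\Q)$. By Mayer--Vietoris, $H_2(M;\Q)$ is then spanned by classes from $X$ and $X'$, so $b^\pm(M)=b^\pm(X)$. Now apply Theorem~\ref{thm:filling}.

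If $b_1(X)=0$, the intersection form of $X$ has nullity one, so $b_2(X)=2\min b^\pm(X)+|\sigma(X)|+1$. The corollary follows from \eqref{eq:B}.
\end{proof}

\begin{rmk}
Suppose instead that $K$ bounds a null-homologous surface of genus $g$ in a punctured closed spin $4$-manifold $Z$. Use the punctured $Z$ in place of $D^4$ above. Then $b^\pm(X')=b^\pm(Z)$, and the same argument gives
\[
\min\{b^+(X)+b^-(Z),\ b^-(X)+b^+(Z)\}\ge B\big(\tfrac14|\sigma(X)-\sigma(Z)|-g\big).
\]
This extends \cite[Theorem~1.6]{MMP} to all genera.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Blow up $\Sigma\cdot\Sigma$ points of $\Sigma$ to get a characteristic surface of square zero in $Z\#(\Sigma\cdot\Sigma)\overline{\mathbb{CP}}{}^2$. Its exterior $M$ is spin, with $\sigma(M)=\sigma(Z)-\Sigma\cdot\Sigma$. All classes from $M$ are orthogonal to a non-torsion class of square zero, so $b^+(M)\le b^+(Z)-1$. Apply Theorem~\ref{thm:filling}.
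\end{proof}

The remainder of this section proves Theorem~\ref{thm:filling}. We use the conventions of \cite[\S4]{KM}. Unmarked norms are $L^2$ norms.

\subsection{The equations on $S^1\times\Sigma$}

Give $Y=S^1\times\Sigma$ a product metric, with $S^1=\R/2\pi\Z$, and any spin structure. We write a spin$^c$ connection as the spin connection plus an imaginary $1$-form $b$, with Dirac operator $D_b=D+\rho(b)$. Put $\tau(\phi)=\rho^{-1}(\phi\phi^*)_0$. The Chern--Simons--Dirac functional and its gradient are
\[
\cL(b,\phi)=\tfrac12\langle b,*db\rangle+\tfrac12\langle\phi,D_b\phi\rangle,\qquad \nabla\cL=(*db+\tau(\phi),\,D_b\phi).
\]
The functional is invariant under all gauge transformations, because $c_1=0$. Let $\cH$ be the space of imaginary harmonic $1$-forms and $\pi$ the orthogonal projection onto it. Write $h\in\cH$ as $h=is\,d\theta+z-\bar z$, where $s\in\R$ and $z$ lies in the space $\cH^{0,1}\cong\C^g$ of harmonic $(0,1)$-forms on $\Sigma$.

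The spin structure is a product, and on $\Sigma$ it is given by a square root $L$ of the canonical bundle. A spinor on $Y$ is a pair
\[
\phi=(\alpha,\bar\beta)=(2\pi)^{-1/2}\sum_n(\alpha_n,\bar\beta_n)e^{in\theta},\qquad \alpha_n,\beta_n\in\Gamma(\Sigma;L).
\]
Here $n$ runs over $\Z$ or over $\Z+\frac12$, according to the spin structure on the circle. For a suitable direction of $\theta$ we have $D_h=\gamma(-i\partial_\theta+s)+D_{\Sigma,z}$, where $\gamma=\operatorname{diag}(1,-1)$ anticommutes with the twisted Dirac operator $D_{\Sigma,z}$ of $\Sigma$. Therefore
\begin{equation}\label{eq:Q}
Q_h(\phi):=\langle\phi,D_h\phi\rangle=\sum_n\Big((n+s)\big(\|\alpha_n\|^2-\|\beta_n\|^2\big)+\re W_z(\alpha_n,\beta_n)\Big),
\end{equation}
where, for a constant $c_0\neq0$,
\[
W_z(\alpha,\beta)=c_0\int_\Sigma\beta\,(\bar\partial+z)\alpha .
\]
This function is holomorphic in $(z,\alpha,\beta)$. An element $u\in S^1$ acts by $(h,\alpha,\beta)\mapsto(h,u\alpha,u^{-1}\beta)$. The element $j$ acts by $(h,\alpha,\beta)\mapsto(-h,-\beta,\alpha)$, exchanging the modes $n$ and $-n$. Stokes' theorem gives $W_{-z}(-\beta,\alpha)=W_z(\alpha,\beta)$.

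\begin{lem}\label{lem:linear}
If $h\in\cH$, $D_h\phi=0$ and $\pi\tau(\phi)=0$, then $\phi=0$.
\end{lem}

\begin{proof}
On the $n$th mode, $D_h^2=(n+s)^2+D_{\Sigma,z}^2$. So only the mode $n=-s$ can occur, and $(\bar\partial+z)\alpha_n=0=(\bar\partial-z)\beta_n$. In particular $\alpha_n\beta_n$ is a holomorphic $1$-form. The condition $\pi\tau(\phi)=0$ says that the derivatives of \eqref{eq:Q} in $s$ and $z$ vanish. The first gives $\|\alpha_n\|=\|\beta_n\|$. The second says that $\alpha_n\beta_n$ pairs to zero with $\cH^{0,1}$, so $\alpha_n\beta_n=0$. Both factors are holomorphic sections on a connected surface, so one vanishes, and then both do.
\end{proof}

The critical points of $\cL$ can be degenerate. The next lemma is a global {\L}ojasiewicz inequality, which we will use to bound lengths of flow lines as in \cite{MMR}.

\begin{lem}\label{lem:loj}
There is a constant $C$ such that every smooth $(b,\phi)$ satisfies
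\[
|\cL(b,\phi)|\le C(\nu^2+\nu^{3/2}),\qquad\text{where }\nu=\|\nabla\cL(b,\phi)\|.
\]
\end{lem}

\begin{proof}
It suffices to show that $\|\phi\|_{L^4}^2\le C\nu$. Indeed, this gives $\|db\|\le C\nu$, hence $|\langle b,*db\rangle|\le C\|db\|^2\le C\nu^2$, and also $|\langle\phi,D_b\phi\rangle|\le C\nu^{3/2}$.

Suppose instead that $\nu_i/\|\phi_i\|_{L^4}^2\to0$ along a sequence $(b_i,\phi_i)$. The Weitzenb\"ock formula gives
\[
\nu^2=\int_Y|db|^2+|\nabla_b\phi|^2+\tfrac14|\phi|^4+\tfrac14\mathrm{scal}\,|\phi|^2 .
\]
So $\|\phi_i\|_{L^4}$ is bounded, $\nu_i\to0$, and $\|db_i\|$ and $\|\nabla_{b_i}\phi_i\|$ are bounded. After gauge transformations, $b_i$ is coclosed with bounded harmonic part. Then $(b_i,\phi_i)$ is bounded in $L^2_1$, and a subsequence converges in $L^4$ to a critical point of $\cL$. A critical point pulls back to a Seiberg--Witten solution on the K\"ahler surface $S^1\times Y$ with determinant line of degree zero. Such a solution is reducible \cite[\S7.2]{Mo}. So the limit is $(h,0)$ with $h\in\cH$.

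Put $\psi_i=\phi_i/\|\phi_i\|_{L^4}$. Then $\|D_{b_i}\psi_i\|\le\nu_i/\|\phi_i\|_{L^4}\to0$, so $\psi_i$ is bounded in $L^2_1$. A subsequence converges in $L^4$ to some $\psi\ne0$ with $D_h\psi=0$. Since $\pi(*db_i)=0$, we also have $\|\pi\tau(\psi_i)\|\le\nu_i/\|\phi_i\|_{L^4}^2\to0$. This contradicts Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Obtaining a boundary condition}

For large $\lambda$, let $I$ be the set of modes with $|n|\le\lambda$. Let $U\subset\Gamma(\Sigma;L)$ be spanned by the eigenvectors of $D_{\Sigma,0}^2$ with eigenvalue at most $\lambda^2$. Let $V_0$ be the space of spinors with modes in $I$ and with all $\alpha_n,\beta_n\in U$. Put
\[
N=\dim_\C U,\qquad d=\dim_\C V_0=2N|I|.
\]
The space $V_0$ is invariant under $D$ and $G$, and $|D|\ge\lambda$ on its orthogonal complement. Split that complement as $V_-\oplus V_+$ by the sign of $D$, and write $\phi=\phi_-+\phi_0+\phi_+$. The involution $\phi(\theta)\mapsto\gamma\phi(-\theta)$ anticommutes with $D$ and preserves $V_0$. So the spectrum of $D$ is symmetric, both on $V_0$ and on the whole space.

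\begin{prop}\label{prop:top}
Let $P=\HH^r\oplus\tR^k$, where $4r+k\ge d+g$ and $k\le2N$. There is a $G$-map from
\[
\cN=\{(h,\phi)\in\cH\times V_0:Q_h(\phi)<0\}
\]
to the unit sphere $S(P)$.
\end{prop}

\begin{proof}
We use the following consequence of obstruction theory for sphere bundles. Let $H$ be $S^1$ or $G$, acting freely on a manifold whose quotient is homotopy equivalent to a CW complex of dimension at most $m$. If $P'$ is a representation with $\dim_\R P'\ge m+2$, then $H$-maps from the manifold to $S(P')$ exist and are unique up to $H$-homotopy.

\emph{Step 1: a single mode.} On $\cH^{0,1}\times U\times U$ put $\mu=\|\alpha\|^2-\|\beta\|^2$, and let
\[
\cF=\{\re W<0\},\qquad\mathcal O=\cF\cup\{\mu\ne0\}.
\]
We claim that there is an $H$-map $f:\mathcal O\to S(P')$ whenever $\dim_\R P'\ge2N+g$.

Scaling $(\alpha,\beta)$ by $(-W)^{-1/2}$ is an equivariant homotopy equivalence from $\cF$ to $\{W=-1\}$. The quotient $\{W=-1\}/S^1$ is a bundle with fibre $\R$ over
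\[
A=\{(z,\alpha\otimes\beta):W_z(\alpha,\beta)=-1\}\subset\cH^{0,1}\times(U\otimes U).
\]
This is a closed algebraic subset. It is smooth of complex dimension $2N+g-2$, because the nonzero tensors of rank one form a smooth cone of dimension $2N-1$, and $W$ is linear in the tensor. The element $j$ acts on $A$ by $(z,\xi)\mapsto(-z,-\xi^T)$. This action is free, since a tensor of rank one is not skew. So $A$ and $A/j$ are smooth affine varieties. By the Andreotti--Frankel theorem \cite[Theorem~7.2]{Mi}, a smooth affine variety of complex dimension $m$ has the homotopy type of a CW complex of dimension at most $m$. Hence $\cF/S^1$ and $\cF/G$ have the homotopy types of complexes of dimension at most $2N+g-2$.

It follows that there is an $H$-map $f_0:\cF\to S(P')$. The set $\{\alpha\ne0\}$ contains $\cF$, and its quotient by $S^1$ is homotopy equivalent to $\mathbb{CP}^{N-1}$. So there is an $S^1$-map $f_1:\{\alpha\ne0\}\to S(P')$. On $\cF$ there is an $S^1$-homotopy $f_t$ from $f_0$ to $f_1$, and we take $f_t=f_1$ for $t\ge\frac12$. On $\mathcal O\cap\{\mu\ge0\}$ define $f=f_t$, where
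\[
t=\frac{\mu}{\mu+\max(-\re W,0)}.
\]
This is well defined and continuous, since $t<1$ only on $\cF$ and $t>0$ only where $\alpha\neq0$. It equals $f_0$ where $\mu=0$. If $H=G$, extend $f$ over $\{\mu\le0\}$ using $j$, which changes the sign of $\mu$. If $H=S^1$, repeat the construction there with $\beta$ in place of $\alpha$. This proves the claim.

\emph{Step 2: an interval of values of $s$.} Let $J$ be an open interval containing at most one point of $I$, and let $\cN_J$ be the part of $\cN$ where $s\in J$. Take $H=G$ if $J=-J$, and $H=S^1$ otherwise. When $n+s\ne0$, the $n$th term of \eqref{eq:Q} is definite, with opposite signs, on the subspaces $\alpha_n=0$ and $\beta_n=0$. So on $V_0$ it is a nondegenerate Hermitian form of signature $(N,N)$.

Suppose that $J\cap I=\emptyset$. The negative eigenspaces of $Q_h$ form an $H$-bundle of real rank $d$ over the equivariantly contractible space $J\times\cH^{0,1}$. So $\cN_J$ is equivariantly homotopy equivalent to $S^{d-1}$, whose quotient has dimension $d-2$. Thus $H$-maps $\cN_J\to S(P)$ exist and are unique up to homotopy.

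Suppose that $J\cap I=\{-n\}$; if $H=G$ then $n=0$. The negative eigenspaces of $Q_h$ on the modes other than $n$ form a trivial $H$-bundle. Its fibre $P''$ has real dimension $d-2N$, and is a sum of copies of $\C$ if $H=S^1$ and of $\HH$ if $H=G$. Let $y(h,\phi)\in P''$ be the component of $\phi$ in this bundle. Since $4r\ge d-2N$, we can write $P=P'\oplus P''$, and then $\dim_\R P'\ge2N+g$. Let $Q^{(n)}$ be the $n$th term of \eqref{eq:Q}. Where $Q^{(n)}<0$, we have $(z,\alpha_n,\beta_n)\in\mathcal O$. So
\[
\big(\max(-Q^{(n)},0)\,f(z,\alpha_n,\beta_n),\ y(h,\phi)\big)\in P'\oplus P''
\]
is continuous and $H$-equivariant. It has no zeros on $\cN_J$, because $y=0$ and $Q_h(\phi)<0$ force $Q^{(n)}<0$. Normalising it gives an $H$-map $\cN_J\to S(P)$.

\emph{Step 3: patching.} Cover $\R$ by a chain of open intervals $J_{-l},\dots,J_l$ with $J_{-i}=-J_i$. Choose them so that each contains at most one point of $I$, only consecutive intervals overlap, and the overlaps miss $I$. Step 2 gives maps on $\cN_{J_i}$ for $i\ge0$, and shows that they are $S^1$-homotopic on the overlaps. Run these homotopies with a cutoff function of $s$ as parameter. The result is an $S^1$-map on $\cN\cap\{s\ge0\}$ which is $G$-equivariant where $s=0$. Extend it over $\{s\le0\}$ using $j$.
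\end{proof}

Write a coclosed imaginary $1$-form as $b=h+b^\perp$, with $h=\pi b$. Let $\Pi_-(b,\phi)$ consist of $\phi_-$ and the projection of $b$ to the strictly negative eigenspaces of $*d$. Let $\|\cdot\|_{1/2}$ be the $L^2_{1/2}$ norm defined using the spectra of $*d$ and $D$.

\begin{prop}\label{prop:bc}
Fix $R>0$ and $k\ge0$. For all large $\lambda$ and every $r$ with $4r+k\ge d+g$, there are constants $\epsilon,c>0$ and a continuous $G$-map
\[
\Psi:\{h\in\cH:\|h\|\le R\}\times V_0\to P=\HH^r\oplus\tR^k,\qquad\Psi(h,0)=0,
\]
with the following property. If $b$ is coclosed, $\|h\|\le R$, $\|(b^\perp,\phi)\|_{1/2}\le2\epsilon$, $\Pi_-(b,\phi)=0$ and $\Psi(h,\phi_0)=0$, then
\[
\cL(b,\phi)\ge c\,\|(b^\perp,\phi)\|_{1/2}^2 .
\]
\end{prop}

\begin{proof}
Regard $Q$ as a function on $\cH\times S(V_0)$, with the $L^2$ metric. Its gradient is
\[
\nabla Q=2\big(\pi\tau(\phi),\ (D_h\phi)_0-Q_h(\phi)\phi\big).
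\]
The first component has norm at most a constant $C_0$ independent of $\lambda$. We claim that for some $\eta\in(0,1)$,
\[
\|\nabla Q\|\ge\eta\quad\text{whenever}\quad\lambda\ge1/\eta,\quad\|h\|\le R+C_0,\quad|Q|\le\eta .
\]
If not, there are $\lambda_i\to\infty$, $h_i\to h$ and unit spinors $\phi_i$ with $(D_{h_i}\phi_i)_0\to0$ and $\pi\tau(\phi_i)\to0$. As $D$ preserves $V_0$, the norms $\|D\phi_i\|$ are bounded. So a subsequence converges in $L^2$ to a unit spinor $\phi$ with $\pi\tau(\phi)=0$. Pairing with eigenvectors of $D$ shows that $D_h\phi=0$, contrary to Lemma~\ref{lem:linear}.

Put $\delta=\eta^2/2$, which does not depend on $\lambda$. The time-one downward gradient flow of $Q$ is $G$-equivariant and moves $h$ by at most $C_0$. By the claim, it carries the set
\[
\{(h,\phi)\in\cH\times S(V_0):\|h\|\le R,\ Q_h(\phi)\le\delta\}
\]
into $\cN$. For large $\lambda$ we have $k\le2N$, so Proposition~\ref{prop:top} gives a $G$-map $F$ from this set to $S(P)$. Define $\Psi(h,0)=0$ and, writing $\hat\phi=\phi/\|\phi\|$,
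\[
\Psi(h,\phi)=\|\phi\|\,\max\big(\delta-Q_h(\hat\phi),0\big)\,F(h,\hat\phi).
\]
Then $\Psi(h,\phi_0)=0$ implies $Q_h(\phi_0)\ge\delta\|\phi_0\|^2$.

Let $\kappa$ bound the operator norm of $\rho(h)$ for $\|h\|\le R$, and take $\lambda\ge2\kappa+4\kappa^2/\delta$. If $\phi_-=0$ and $\Psi(h,\phi_0)=0$, then
\begin{align*}
Q_h(\phi)&\ge\delta\|\phi_0\|^2-2\kappa\|\phi_0\|\|\phi_+\|-\kappa\|\phi_+\|^2+\langle\phi_+,D\phi_+\rangle\\
&\ge\tfrac\delta2\|\phi_0\|^2+\tfrac12\langle\phi_+,D\phi_+\rangle .
\end{align*}
Finally,
\[
2\cL(b,\phi)=\langle b^\perp,*db^\perp\rangle+Q_h(\phi)+\langle\phi,\rho(b^\perp)\phi\rangle .
\]
Under our hypotheses, the first two terms together are at least a positive multiple of $\|(b^\perp,\phi)\|_{1/2}^2$. The last is $O(\|(b^\perp,\phi)\|_{1/2}^3)$, because $L^2_{1/2}(Y)\subset L^3(Y)$. The inequality follows for small $\epsilon$.
\end{proof}

\subsection{Solutions on a long neck}

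Let $M$ be as in Theorem~\ref{thm:filling}. Spin surgery on an interior loop of infinite order in $H_1(M)$ lowers $b_1$ and preserves $b^\pm$. So we assume from now on that $b_1(M)=0$. Fix a metric on $M$ which is a product near $Y$, and put $M_T=M\cup[0,T]\times Y$.

For an imaginary $1$-form $a$ and a positive spinor $\Phi$ on $M_T$, put $x=(a,\Phi)$ and
\[
\SW(x)=\big(\rho(d^+a)-(\Phi\Phi^*)_0,\ D^+\Phi+\rho(a)\Phi\big).
\]
Write $\cL(t)$ and $h(t)$ for the values of $\cL$ and $\pi b$ on the restriction $(b,\phi)$ of $x$ to $\{t\}\times Y$. For $x\in L^2_1$, the energy identity \cite[\S4.5]{KM} reads
\begin{equation}\label{eq:energy}
\int_{M_T}\Big(|da|^2+|\nabla_a\Phi|^2+\tfrac14|\Phi|^4+\tfrac14\mathrm{scal}\,|\Phi|^2\Big)+2\cL(T)=\|\SW(x)\|^2 .
\end{equation}

\begin{lem}\label{lem:neck}
There are constants $R_0$ and $C_1$, independent of $T$, such that every $L^2_2$ solution of $\SW(x)=0$ on $M_T$ with $d^*a=0$ and $\cL(T)\ge0$ satisfies
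\[
\|h(T)\|\le R_0,\qquad\cL(T)\le C_1T^{-3}.
\]
\end{lem}

\begin{proof}
The solution is smooth in the interior. On the neck it is gauge equivalent to a downward gradient flow line of $\cL$. So, with $\nu(t)=\|\nabla\cL\|$, we have $\dot\cL=-\nu^2$ and $\|\dot h\|\le\nu$. In particular $\cL(0)\ge\cL(t)\ge0$. Applying \eqref{eq:energy} on $M=M_0$ gives
\[
\|da\|^2_{L^2(M)}+2\cL(0)\le\tfrac1{16}\int_M\mathrm{scal}^2 ,
\]
which bounds both terms on the left. Since $b_1(M)=0$, each harmonic $2$-form $\omega$ on $Y$ extends to a closed form $\tilde\omega$ on $M$. We have $\int_Yh(0)\wedge\omega=\int_Mda\wedge\tilde\omega$, so $h(0)$ is bounded too.

As $\cL(t)$ is uniformly bounded, Lemma~\ref{lem:loj} gives $\nu\ge c_1\cL^{2/3}$ for a uniform $c_1>0$. While $\cL>0$, it follows that
\[
\frac{d}{dt}\cL^{1/3}\le-\frac{c_1}3\nu,\qquad\frac{d}{dt}\cL^{-1/3}\ge\frac{c_1^2}3 .
\]
If $\cL$ reaches $0$ it stays there, and $\nu=0$ from then on. The first inequality bounds $\int_0^T\nu\,dt$, and hence $h(T)$. The second gives $\cL(T)\le27c_1^{-6}T^{-3}$.
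\end{proof}

We now work in Khandhawit's double Coulomb slice, where $d^*a=0$ and the boundary value $b$ of $a$ is coclosed on $Y$. This slice contains no nonzero exact form \cite[\S2]{Kh}. From here on, $(b,\phi)$ denotes the restriction of $x$ to $\partial M_T$. By \cite[\S3]{Kh}, the operator
\[
\ell(x)=\big(\rho(d^+a),\ D^+\Phi,\ \Pi_-(b,\phi)\big)
\]
is Fredholm from the $L^2_m$ completion of the slice to the $L^2_{m-1}$ and $L^2_{m-1/2}$ completions of its targets. We need $m=1,2$. The result is stated there for larger $m$, but its proof, which rests on \cite[\S17]{KM}, applies to all $m\ge1$.

If the projection onto all nonpositive eigenspaces is used in place of $\Pi_-$, the form part has index $b_1(M)-b^+(M)-b_1(Y)$ \cite[\S3]{Kh}. With that projection the spinor part has complex index $-\frac18\sigma(M)-\frac12\dim_\C\ker D$, by \cite{APS}. Indeed, the eta invariant of $D$ vanishes because its spectrum is symmetric, and that of the signature operator vanishes because $Y$ has an orientation-reversing isometry. Passing to $\Pi_-$ removes from the target the space $\cH$ and the nonpositive part of $V_0$. The latter has complex dimension $\frac12(d+\dim_\C\ker D)$. So, as a virtual representation of $G$,
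\begin{equation}\label{eq:index}
\operatorname{ind}\ell=w\,\HH-b^+(M)\,\tR,\qquad w=\tfrac14d-\tfrac1{16}\sigma(M).
\end{equation}
As $w$ is an integer and $d$ is even, $8$ divides $\sigma(M)$.

The operator $\ell$ is injective on forms. For if $\ell(a,0)=0$, then $\cL(T)\ge0$, so \eqref{eq:energy} gives $da=0$. Then $a$ is exact, hence zero.

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Let $e=-\frac14\sigma(M)-g$, fix $p\ge1$, and put $k=\max(0,4p-e)$. We must show that $b^+(M)+k\ge\fq(p)$.

Put $R=R_0+1$, take $\lambda$ large, and let $r=w-p$. By \eqref{eq:index},
\[
4r+k=d+g+e-4p+k\ge d+g .
\]
So Proposition~\ref{prop:bc} provides $\Psi$, $\epsilon$ and $c$. Fix $T$ with $C_1T^{-3}<c\epsilon^2$. On the part of the $L^2_2$ slice where $\|h\|\le R$, define the $G$-map
\[
\Theta(x)=\big(\SW(x),\ \Pi_-(b,\phi),\ \Psi(h,\phi_0)\big).
\]
Let $\mathcal Z$ be the set of its zeros with $\|(b^\perp,\phi)\|_{1/2}\le\epsilon$. On $\mathcal Z$, Proposition~\ref{prop:bc} gives $\cL(T)\ge c\|(b^\perp,\phi)\|_{1/2}^2\ge0$. Lemma~\ref{lem:neck} then shows that
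\begin{equation}\label{eq:strict}
\|h\|<R\quad\text{and}\quad\|(b^\perp,\phi)\|_{1/2}<\epsilon\qquad\text{on }\mathcal Z .
\end{equation}

\emph{The set $\mathcal Z$ is bounded in $L^2_2$.} Constants may now depend on $T$. Let $x_i=(a_i,\Phi_i)$ be a sequence in $\mathcal Z$; we find a subsequence bounded in $L^2_2$. By \eqref{eq:energy}, $\|da_i\|$, $\|\nabla_{a_i}\Phi_i\|$ and $\|\Phi_i\|_{L^4}$ are bounded. Since $\ell$ is Fredholm and injective on forms,
\begin{equation}\label{eq:forms}
\|a\|_{L^2_1}\le C\|da\|\quad\text{for $a$ in the slice with }\Pi_-(b,0)=0 .
\end{equation}
Hence $x_i$ is bounded in $L^2_1$. Pass to a subsequence converging to some $x$, weakly in $L^2_1$ and strongly in $L^3$. Then $\SW(x)=0$.

Let $\mathfrak m$ be the symmetric bilinear map giving the quadratic part of $\SW$, and put $y_i=x_i-x$. Multiplication by a fixed $L^4$ section is compact from $L^2_1$ to $L^2$, so
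\[
\SW(y_i)=-2\mathfrak m(x,y_i)\longrightarrow0\quad\text{in }L^2 .
\]
The boundary values of $y_i$ lie in $\ker\Pi_-$ and tend weakly to $0$ in $L^2_{1/2}$. Their components in the finite-dimensional spaces $\cH$ and $V_0$ therefore tend to $0$, and deleting these changes $\cL$ by $o(1)$. What remains has norm at most $2\epsilon$ and satisfies the hypotheses of Proposition~\ref{prop:bc}. So $\liminf\cL(y_i|_{\partial M_T})\ge0$. Now apply \eqref{eq:energy} to $y_i$. It shows that $\Phi_i\to\Phi$ in $L^4$ and $da_i\to da$ in $L^2$. By \eqref{eq:forms}, $x_i\to x$ in $L^4$.

Given $\zeta>0$, choose a smooth $x'$ with $\|x_i-x'\|_{L^4}<\zeta$ for large $i$. The Fredholm estimate for $m=2$ and the embedding $L^2_2\subset L^4_1$ give
\begin{align*}
\|x_i\|_{L^2_2}&\le C\big(\|\mathfrak m(x_i,x_i)\|_{L^2_1}+\|x_i\|\big)\\
&\le C'\zeta\|x_i\|_{L^2_2}+C'(1+\|x'\|_{L^\infty})\|x_i\|_{L^2_1},
\end{align*}
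with $C'$ independent of $\zeta$. Taking $\zeta<1/(2C')$ gives the bound.

\emph{Finite-dimensional approximation.} Choose $R'$ larger than the $L^2_2$ bound on $\mathcal Z$, and let
\[
\cU=\big\{x:\|h\|<R,\ \|(b^\perp,\phi)\|_{1/2}<\epsilon,\ \|x\|_{L^2_2}<R'\big\}.
\]
This is a bounded, convex, $G$-invariant open neighbourhood of $0$. By \eqref{eq:strict}, $\Theta$ has no zeros on $\partial\cU$. Write $\Theta=\ell'+\chi$, where $\ell'=(\ell,0)$ has zero component in $P$. The map $\chi$ is continuous and compact on $\overline{\cU}$, because multiplication $L^2_2\times L^2_2\to L^2_1$ is compact and $P$ is finite-dimensional. As $\ell'$ is Fredholm, $\Theta(\partial\cU)$ is closed. So $\|\Theta\|\ge\epsilon_1$ on $\partial\cU$ for some $\epsilon_1>0$.

Choose a finite-dimensional subrepresentation $E$ of the target which surjects onto the cokernel of $\ell'$, and whose orthogonal projection satisfies $\|\chi-\pi_E\chi\|<\epsilon_1$ on $\overline\cU$. Put $E'=(\ell')^{-1}(E)$. Then $\ell'+\pi_E\chi$ maps $\partial\cU\cap E'$ to $E\setminus\{0\}$. By radial projection it gives a $G$-map $S(E')\to S(E)$, and by suspension a pointed $G$-map $S^{E'}\to S^E$.

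The $S^1$-fixed configurations are those with $\Phi=0$. There $\chi=0$, since $\Psi(h,0)=0$, and $\ell'$ is injective. Both $E$ and $E'$ are sums of copies of $\HH$ and $\tR$, and
\[
E'-E=\operatorname{ind}\ell-P=p\,\HH-(b^+(M)+k)\,\tR .
\]
Theorem~\ref{thm:HLSX} gives $b^+(M)+k\ge\fq(p)$.
\end{proof}

\section{Examples}\label{sec:examples}

We first show that the bounds are attained, and then apply them to twisted knots and to closed spin manifolds.

\subsection{Sums of torus knots}

In Theorem~\ref{thm:main}, $e+g$ is even because $8$ divides $\sigma(X)$. If $g=0$, then $4$ divides $e$ by Rokhlin's theorem. Call a pair of integers $g,e\ge0$ \emph{admissible} if it meets these conditions.

\begin{prop}\label{prop:sharp}
Every admissible pair $(g,e)$ is realised by a knot $K$, a surface and a spin $4$-manifold $X$ as in Theorem~\ref{thm:main}, with $\min b^\pm(X)=\lfloor3e/4\rfloor$. In particular, Theorem~\ref{thm:main} is optimal for all $g$ when $e\le13$. For every odd $g$, equality can hold in the first inequality of Corollary~\ref{cor:main}, with $X$ simply connected.
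\end{prop}

\begin{proof}
For odd $g$, let $K_g=T_{2,g}\#T_{2,g+2}$, which has Seifert genus $g$. A positive full twist on $g$ strands turns $T_{g,2}$ into $T_{g,g+2}$. A negative full twist on $g+2$ strands turns this into $T_{-2,g+2}$. So these two twists turn $K_g$ into the slice knot $T_{-2,g+2}\#T_{2,g+2}$.

Now let $K=K_{g_1}\#\cdots\#K_{g_m}$, with each $g_i$ odd and $g=\sum g_i$. We follow the procedure of \cite[\S2]{DV}. Start from the trace of $0$-surgery on $K$, and realise the twists by $m$ positive and $m$ negative blow-ups. All the linking numbers are odd, so the knot is characteristic. It is now slice, with framing
\[
\sum_i\big(g_i^2-(g_i+2)^2\big)=-(4g+4m).
\]
Blow up $4g+4m-1$ meridians positively. A slice disk and the core of the handle then form a characteristic sphere of square $-1$, which we blow down. The result is a simply connected spin manifold $X$ bounded by $S^3_0(K)$, with
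\[
\sigma(X)=4g+4m,\qquad b^-(X)=m-1,\qquad e=m .
\]
For $m=1$ we get $b_2(X)=4g+5$, so $4b_2(X)+4g=5|\sigma(X)|$.

Taking $m=1,2,3$ realises all admissible pairs with $1\le e\le3$ and $g\ge e$. The pair $(1,3)$ is realised by a trefoil and the complement of a cusp neighbourhood in the $K3$ surface, which has $\sigma=-16$ and $b^+=2$. The pair $(0,0)$ is realised by $S^2\times D^2$. For even $g\ge2$, the pair $(g,0)$ comes from $(g-1,1)$ by adding a handle to the surface. Finally, connected sum with a suitably oriented $K3$ surface raises $e$ by $4$ and $\min b^\pm$ by $3$. Optimality for $e\le13$ follows from \eqref{eq:B}.
\end{proof}

\subsection{Twisted knots}\label{sec:twist}

The procedure of \cite{DV} blows up until the characteristic link is trivial. Theorem~\ref{thm:char} lets us stop at any knot.

\begin{prop}\label{prop:twist}
Suppose that $K$ is obtained from a knot $J$ by $m\ge1$ positive and $n$ negative full twists. Suppose that the algebraic numbers of strands in these twists are odd integers $d_1,\dots,d_m$ and $d'_1,\dots,d'_n$, and that $f=\sum d_i^2-\sum(d'_i)^2\ge0$. Then
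\[
g_4(K)+g_4(J)\ge\tfrac14(f-9m+n)+1 .
\]
\end{prop}

\begin{proof}
The twists give an annulus between $J$ and $K$ in a twice-punctured copy of $Z=m\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, for a suitable choice of orientation. Cap it off to get a characteristic surface of genus $g=g_4(K)+g_4(J)$ and square $f$. Theorem~\ref{thm:char} and \eqref{eq:B} give $2(m-1)\ge\frac14(f-m+n)-g-1$.
\end{proof}

Thus $K$ is not slice whenever $4g_4(J)<f-9m+n+4$. Removing the genus of $J$ by stabilisation would put $8g_4(J)$ on the left, up to an additive constant. The proposition is sharp for $J=T_{-2,g+2}$ and $K=T_{2,g}$ with $g$ odd, where $m=n=1$ and $f=4g+4$.

\subsection{Closed spin manifolds}

Theorem~\ref{thm:filling} also improves the $10/8$ inequality for closed manifolds containing homologically independent tori that share a circle.

\begin{prop}
Let $Z$ be a closed spin $4$-manifold with $\sigma(Z)=-16p\le0$. Suppose that $Z$ contains $S^1\times H_g$, where $H_g$ is a $3$-dimensional handlebody of genus $g$, and that $H_2(S^1\times H_g;\Q)\to H_2(Z;\Q)$ is injective. Then
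\[
b^+(Z)\ge g+B(4p-g)\ge2p+\lfloor g/2\rfloor .
\]
In particular, $Z$ satisfies the $11/8$ inequality $b^+(Z)\ge3p$ if $g\ge2p$.
\end{prop}

\begin{proof}
The exterior $M$ of $S^1\times H_g$ has $\sigma(M)=\sigma(Z)$. Its classes are orthogonal to an isotropic subspace of dimension $g$, so $b^+(M)\le b^+(Z)-g$. Apply Theorem~\ref{thm:filling} and \eqref{eq:B}.
\end{proof}

Proposition~\ref{prop:sharp} suggests that $B(e)$ can be replaced by $\lfloor3e/4\rfloor$ for all $e$. Taking $K$ to be the unknot and $X=Z\#(S^2\times D^2)$ shows that this would imply the $11/8$ conjecture. The first value not covered here is $e=14$, where we obtain $9$ and the examples give $10$. Since the bound in Theorem~\ref{thm:HLSX} is best possible \cite{HLSX}, reaching $\lfloor3e/4\rfloor$ will need more than the existence of an equivariant map between spheres.

\end{document}
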